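\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{mainresult}{Main Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\norm}[2]{\left|#1\right|_{#2}}
\newcommand{\ex}{\mathrm e}
\newcommand{\ed}{\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\clB}{\mathcal B}
\newcommand{\clE}{\mathcal E}
\newcommand{\clL}{\mathcal L}
\newcommand{\clR}{\mathcal R}
\newcommand{\clS}{\mathcal S}
\newcommand{\clY}{\mathcal Y}
\newcommand{\ttr}{\mathtt r}
\newcommand{\tte}{\mathtt e}

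\begin{document}

\title[Observers with one moving point sensor]{Exact observers for parabolic equations with a single slowly moving point sensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{93B07, 93C20, 35K58, 93B05}

\begin{abstract}
One point sensor is shown to determine the state of a nonautonomous semilinear parabolic equation exactly, in arbitrarily short time, with Lipschitz stability, and in any space dimension. The sensor has to move, but it may move arbitrarily slowly inside an arbitrarily small ball: almost every smooth path works. The result covers second-order equations whose data are only measurable in time and space. It also covers the Kuramoto--Sivashinsky and Navier--Stokes equations with spatially analytic forces. No genericity is required of the equation. By duality, heat equations with bounded coefficients are null controllable by one scalar control acting at a slowly moving point. In dimension two or higher, no finite family of static or analytically moving point sensors has the same property, even for the heat equation.
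\end{abstract}

\maketitle

\section{Introduction}
We ask how few point measurements are needed to recover the state of a semilinear parabolic equation. Our applications are a general second-order equation, the Kuramoto--Sivashinsky equation, and the Navier--Stokes system,
\begin{subequations}\label{models}
\begin{align}
&\p_ty-\Delta y=F(t,x,y,\nabla y),\label{RD}\\
&\p_ty+\nu\Delta^2y+\nu_1\Delta y+\tfrac{\nu_0}{2}|\nabla y|^2=f,\label{KS}\\
&\p_ty-\nu\Delta y+(y\cdot\nabla)y+\nabla P=f,\qquad \operatorname{div}y=0,\label{NS}
\end{align}
\end{subequations}
for $t>0$ and $x$ in a spatial domain $\Omega$ of arbitrary dimension $d$. The constants $\nu,\nu_0,\nu_1$ are positive.

In~\eqref{RD}, $\Omega$ is either a flat torus or a bounded connected smooth domain with prescribed Dirichlet data. The function $F$ is measurable in $(t,x)$ and of class $C^1$ in $(y,\nabla y)$. Its first derivatives in $(y,\nabla y)$ are bounded and H\"older continuous on bounded sets of these variables, uniformly in $(t,x)$. There is no sign or growth condition, so solutions may blow up. In~\eqref{KS} and~\eqref{NS}, $\Omega$ is a flat torus. The force is measurable in time, and $f(t,\cdot)$ extends holomorphically to a fixed complex strip, with a bound independent of $t$.

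A solution, continuous in time with values in $L^2(\Omega)$, is called \emph{$R$-bounded} on a time interval if throughout that interval
\[
\norm{y(t)}{W^{1,\infty}}\le R\ \text{ for~\eqref{RD}},\qquad
\norm{\nabla y(t)}{W^{d+1,2}}\le R\ \text{ for~\eqref{KS}},\qquad
\norm{y(t)}{W^{d+2,2}}\le R\ \text{ for~\eqref{NS}}.
\]

The reference state $y_\ttr$ is an unknown solution. All that we measure is its value at the current position $\gamma(t)\in\Omega$ of one sensor,
\begin{equation}\label{output}
w(t)=y_\ttr(t,\gamma(t)).
\end{equation}
We want this signal to determine the state in finite time and in a stable way. That is, we want
\begin{equation}\label{goal}
\norm{y(t_0+T)-\tilde y(t_0+T)}{L^2(\Omega)}\le\Gamma\int_{t_0}^{t_0+T}\bigl|y(t,\gamma(t))-\tilde y(t,\gamma(t))\bigr|\,\ed t
\end{equation}
for all solutions $y,\tilde y$ which are $R$-bounded on $[t_0,t_0+T]$.

\begin{mainresult}
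Fix one of the equations~\eqref{models}, together with its data. Let $\gamma$ be the random perturbation~\eqref{path} of an arbitrary Lipschitz path $\gamma_0$, with an arbitrarily small amplitude $\delta>0$. Then, almost surely, for all $R>0$, $T>0$, and $t_0\ge0$ there is $\Gamma<\infty$ such that~\eqref{goal} holds for all pairs of $R$-bounded solutions. For fixed $(R,T)$, every moment of the best constant $\Gamma$ is bounded independently of $t_0$.
\end{mainresult}

The exceptional set of paths depends on the equation but not on the solutions. In Section~\ref{S:conseq} we derive an observer whose error vanishes for $t\ge T$ and is bounded linearly by the measurement noise when noise is present. We also treat a sensor which drifts and diffuses in the flow, and the dual control problem.

The Appendix shows that two features of the statement are necessary. For $d\ge2$ the conclusion fails for any finite number of real-analytic paths, in particular for static sensors. Also, no smooth path works for all equations at once.

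\subsection{A concrete form for the sensor path}
Let $\delta\in(0,1]$ and let $\gamma_0\colon\R\to\Omega$ be Lipschitz. If $\Omega$ has a boundary, we require that $\gamma_0$ stay at distance at least $2\delta$ from it. Fix $\psi\in C_c^\infty((0,1))$ with $0\le\psi\le1$ and $\psi=1$ on $[\frac14,\frac34]$. Let the vectors $\xi_{j,k}$ be independent and uniformly distributed in the unit ball of $\R^d$. We set
\begin{equation}\label{path}
\gamma(t)\coloneqq\gamma_0(t)+\delta\sum_{j\ge1}\sum_{k\in\Z}\ex^{-j^2}\psi(2^jt-k)\,\xi_{j,k}.
\end{equation}
For every realization we have $|\gamma-\gamma_0|\le\delta/2$, and the $q$th derivative of $\gamma-\gamma_0$ is bounded by $C_q\delta$. Thus a constant $\gamma_0$ gives a $C^\infty$ path with arbitrarily small range, speed, and acceleration. Since $\gamma_0$ is arbitrary, on a torus the paths satisfying~\eqref{goal} are prevalent in $C^\infty$ in the sense of~\cite{HSY}. This is what we mean by almost every smooth path.

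\subsection{Motivation and literature}
Foias and Temam~\cite{FT84} showed that a sufficiently dense finite set of nodes determines the long-time behavior of a viscous flow. Observers based on such measurements were constructed by Azouani, Olson, and Titi~\cite{AOT}. Our starting point is the work of Rodrigues and Seifu~\cite{RS}, who obtain an explicit Luenberger observer for a general class of nonautonomous semilinear equations including~\eqref{KS}. Their sensors fill the domain, their number grows with the size of the solutions and with the decay rate, and the state is recovered as $t\to\infty$.

Far fewer measurements are expected to suffice. Four nodes are determining for the one-dimensional Kuramoto--Sivashinsky equation~\cite{FK}. For autonomous dissipative equations with finitely many equilibria, one generic nonlinear functional is determining~\cite{KKZ}. Kukavica and Robinson~\cite{KR} proved that almost every sufficiently large finite set of points separates a finite-dimensional family of functions whose differences vanish to finite order. These results concern asymptotic or finite-dimensional dynamics and do not give~\eqref{goal}.

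Motion is a classical substitute for a large number of devices. A fast-moving observation window is used for the Navier--Stokes equations in~\cite{BBJ}, and moving point sensors, including Lagrangian ones, are tested numerically in~\cite{FLV}. A single moving actuator stabilizes linear nonautonomous equations in~\cite{AKR}. The works closest to ours are those of Khapalov~\cite{Kh94,Kh17} and of Castro and Zuazua~\cite{CZ}. Khapalov obtains exact observability of the heat equation along specially constructed curves. As far as we know, that construction provides no bound on the speed. Castro and Zuazua prove unique continuation from oscillating sets of lower dimension.

For linear equations, \eqref{goal} is a final-state observability inequality. Such inequalities are known for open sets~\cite{LR,FI} and for space--time sets of positive measure, recently with bounded potentials~\cite{WZ}. For the free heat equation they hold for spatial sets of dimension larger than $d-1$ and for certain smaller sets~\cite{GLMO}. For a static point in dimension one they depend on arithmetic conditions~\cite{Dol}. To our knowledge, for $d\ge2$ and a point moving at bounded speed, \eqref{goal} is new even for $\p_ty=\Delta y$.

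The proof compares two counts. On a time interval of length $1/n$, the normalized differences of solutions can be approximated within $\ex^{-n^2}$ by a family of $\exp(n^{C})$ functions. A difference which does not decay by the factor $\ex^{-n}$ vanishes to order at most $Cn$. Hence a tiny random displacement of the sensor detects it, at the level $\exp(-Cn\log^2n)$, with probability at least $n^{-C}$. A slow smooth path can make $n^B$ independent tiny displacements, with $B$ as large as we wish, and so it detects the whole family. Several ingredients are borrowed. The covering argument comes from the theory of exponential attractors~\cite{EMZ}, the frequency function from Poon~\cite{Poon}, and the final iteration from~\cite{LR,Mil,PW}. The combination of random sampling with a finite order of vanishing is in the spirit of~\cite{KR}.

\subsection{Abstract formulation}\label{sS:abstract}
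Let $H$ be a closed subspace of $L^2(\Omega;\R^\ell)$. For $t_0\in\R$ and $0<T\le2$, put
\[
I_0\coloneqq[t_0,t_0+T],\qquad t_1\coloneqq t_0+\tfrac T4,\qquad I\coloneqq[t_0+\tfrac T2,t_0+T].
\]
Let $\clY$ be a set of functions $I_0\to H$, which play the role of the solutions. With each pair $\pi=(y,\tilde y)\in\clY^2$ we associate operators $U_\pi(t,s)\in\clL(H)$, for $s\le t$ in $I_0$, such that $U_\pi(s,s)$ is the identity and
\[
U_\pi(t,s)U_\pi(s,r)=U_\pi(t,r),\qquad (y-\tilde y)(t)=U_\pi(t,s)(y-\tilde y)(s).
\]
In the applications, $U_\pi$ is the solution operator of the linear equation satisfied by $y-\tilde y$. An \emph{error trajectory starting at $s$} is any function $z(t)=U_\pi(t,s)h$ with $\pi\in\clY^2$ and $h\in H$.

\subsection{Contents and notation}
Section~\ref{S:assump} lists four assumptions, under which the abstract theorem is proved in Section~\ref{S:main}. They are checked for the paths in Section~\ref{S:paths}, for~\eqref{RD} in Section~\ref{S:RD}, and for~\eqref{KS} and~\eqref{NS} in Section~\ref{S:KS}. Section~\ref{S:conseq} contains the proof of the Main Result and its consequences.

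Norms are written $\norm{\cdot}{X}$, and $B(x,\rho)$ is the ball with center $x$ and radius $\rho$. H\"older spaces refer to the Euclidean distance, also in space--time. A dyadic interval is an interval $[k2^{-i},(k+1)2^{-i}]$ with integers $k,i$. The second half of an interval $J$ is denoted $J^+$. We set $\Omega_0\coloneqq\Omega$ for a torus, and $\Omega_0\coloneqq\{x\in\Omega\mid\operatorname{dist}(x,\p\Omega)\ge\delta\}$ otherwise. The positive constants $c,C$ may change from line to line. They never depend on $t_0$, on the scales $n,\rho$, or on the particular solutions.

\section{Assumptions}\label{S:assump}
We fix constants $K\ge3$ and $\kappa\ge1$. The first assumption expresses parabolic smoothing.

\begin{assumption}\label{A:smooth}
We have $\norm{y(t_0)}{H}\le K$ for all $y\in\clY$, and $\norm{U_\pi(t,s)}{\clL(H)}\le K$. Every error trajectory starting at $s$ satisfies
\[
\norm{z}{C^{1/2}([s+\tau,t_0+T]\times\overline\Omega)}\le K\tau^{-\kappa}\norm{z(s)}{H}\qquad\text{for }0<\tau\le1\text{ with }s+\tau\in I_0.
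\]
\end{assumption}

\begin{assumption}\label{A:dep}
For all $\pi,\pi'\in\clY^2$ and all $s\le t$ in $I$,
\[
\norm{U_\pi(t,s)-U_{\pi'}(t,s)}{\clL(H)}\le K\norm{\pi(t_1)-\pi'(t_1)}{H\times H}^{1/\kappa}.
\]
\end{assumption}

Let $J'$ be a compact interval. A closed set $\clE\subset J'\times\overline\Omega$ is called \emph{$(\rho,p)$-thick over $J'$} if, whenever $[t-\rho^2,t]\subset J'$ and $x\in\Omega_0$, there is $t'\in[t-\rho^2,t]$ such that
\[
\operatorname{meas}\{x'\in B(x,\rho)\mid(t',x')\in\clE\}\ge p\operatorname{meas}B(x,\rho).
\]
For $J=[s,s+\frac1n]\subset I$, let $\clS_J$ be the set of error trajectories starting at $s$ with
\[
\norm{z(s)}{H}=1\qquad\text{and}\qquad\norm{z(s+\tfrac1n)}{H}\ge\ex^{-n}.
\]
The next assumption is a quantitative form of strong unique continuation.

\begin{assumption}\label{A:uc}
Let $n\ge K$, $J=[s,s+\frac1n]\subset I$, $z\in\clS_J$, and $0<\rho\le\frac1n$. With $L\coloneqq n\log\frac1\rho$, the set $\{(t,x)\in J^+\times\overline\Omega\mid|z(t,x)|\ge\ex^{-\kappa L}\}$ is $(\rho,L^{-\kappa})$-thick over $J^+$.
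\end{assumption}

The last assumption says that the sensor is unlikely to avoid a given thick set.

\begin{assumption}\label{A:path}
The random continuous path $\gamma\colon I\to\Omega_0$ has the following properties.
\begin{enumerate}
\item[(i)] Its $\frac13$-H\"older seminorm satisfies $\PP([\gamma]_{1/3}>r)\le K\ex^{-r^2/K}$ for all $r>0$.
\item[(ii)] For each integer $j\ge K$ there is $\rho_j\in[\ex^{-2j^2},2^{-j/2}]$ such that, for every dyadic interval $J'\subset I$ of length $|J'|\ge2^{-j}$ and every deterministic set $\clE$ which is $(\rho_j,p)$-thick over $J'$,
\[
\PP\bigl((t,\gamma(t))\notin\clE\text{ for all }t\in J'\bigr)\le\exp\bigl(-p\,2^j|J'|/K\bigr).
\]
\end{enumerate}
\end{assumption}

\section{Observability of the error dynamics}\label{S:main}

\begin{theorem}\label{T:main}
Under Assumptions~\ref{A:smooth}--\ref{A:path} there is a random variable $\Gamma_0$, with $\E\,\Gamma_0^q\le C_q$ for all $q\ge1$, such that the following holds almost surely. For all $s<t$ in $I$ and every error trajectory $z$ starting at $s$,
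\begin{equation}\label{obs}
\norm{z(t)}{H}\le\Gamma_0\exp\Bigl(\frac{C}{t-s}\log^4\frac{\ex}{t-s}\Bigr)\int_s^t|z(r,\gamma(r))|\,\ed r.
\end{equation}
The constant $C$ depends only on $(K,\kappa,T,\Omega,\ell)$, and $C_q$ depends in addition on $q$.
\end{theorem}

\subsection{Auxiliary results}
We first show that smoothing, applied many times, leaves few distinguishable trajectories.

\begin{lemma}\label{L:cover}
Let $X_0,\dots,X_N\subset H$, with $X_0$ of diameter at most $D$, and let $M\ge1$. Suppose that the maps $S_i\colon X_{i-1}\to X_i$ satisfy $\norm{S_iu-S_iv}{C^{1/2}(\overline\Omega)}\le M\norm{u-v}{H}$. Then $X_0$ can be partitioned into at most $\exp(CNM^{2d+1})$ sets whose images under $S_N\circ\dots\circ S_1$ have diameter at most $2^{-N}D$ in $H$.
\end{lemma}

\begin{proof}
The set $S_1X_0$ lies in a translate of the ball of radius $MD$ of $C^{1/2}(\overline\Omega)$. Take a $cM^{-2}$-dense set of at most $CM^{2d}$ points in $\overline\Omega$. Classify the functions in the ball by their values at these points, rounded to multiples of $cD$. There are at most $(CM)^{CM^{2d}}\le\exp(CM^{2d+1})$ classes. For small $c$, each has diameter at most $D/2$ in $H$. Repeat the argument in each class with $S_2$ and $D/2$, and so on.
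\end{proof}

\begin{lemma}\label{L:net}
There is $\kappa_1>0$ such that, for all large integers $n$ and all $J=[s,s+\frac1n]\subset I$, the set $\clS_J$ has a subset of at most $\exp(n^{\kappa_1})$ elements which is $\ex^{-n^2}$-dense in $\clS_J$ for the supremum norm on $J^+\times\overline\Omega$.
\end{lemma}

\begin{proof}
Let $N=n^3$ and divide $[t_0,t_1]$ into $N$ equal steps. The map which advances the values of the functions $y\in\clY$ by one step is well defined, because their differences are error trajectories. By Assumption~\ref{A:smooth} it satisfies the hypothesis of Lemma~\ref{L:cover} with $M=CN^\kappa$. Hence $\clY^2$ splits into at most $\exp(n^C)$ classes, in each of which $\norm{\pi(t_1)-\pi'(t_1)}{H\times H}\le C2^{-N}$.

Choose a representative $\pi_0$ of each class. Divide $[s,s+\frac1{2n}]$ into $N$ equal steps and apply Lemma~\ref{L:cover} to $U_{\pi_0}$, with $M=K(2nN)^\kappa$. This splits the unit ball of $H$ into at most $\exp(n^C)$ sets, in each of which
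\[
\norm{U_{\pi_0}(t,s)(h-h')}{H}\le C2^{-N}\qquad\text{for all }t\in J^+.
\]

We have now partitioned the pairs $(\pi,h)$ with $\norm{h}{H}\le1$ into at most $\exp(n^{\kappa_1})$ classes. Let $z,z'$ be error trajectories from the same class. By Assumption~\ref{A:dep}, $\norm{z(t)-z'(t)}{H}\le C2^{-N/\kappa}$ on $J^+$. By Assumption~\ref{A:smooth}, their $C^{1/2}$ norms there are at most $Cn^\kappa$. The interpolation inequality
\[
\norm{v}{L^\infty}\le C\norm{v}{L^2}^{1/(d+1)}\norm{v}{C^{1/2}}^{d/(d+1)}
\]
gives $|z-z'|\le\ex^{-n^2}$ on $J^+\times\overline\Omega$ for large $n$. It remains to choose one element of $\clS_J$ from each class that contains one.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{L:step}
There are positive integers $i_0$ and $C_1$ with the following property. Let $J=[s,s+\frac1n]\subset I$ be dyadic, with $n=2^i$ and $i\ge i_0$. Then there is an event $G_J$, of probability at least $1-C\ex^{-n^2/K}$, on which every error trajectory starting at $s$ satisfies
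\begin{equation}\label{step}
\norm{z(s+\tfrac1n)}{H}\le\ex^{-n}\norm{z(s)}{H}+\ex^{C_1ni^2}\int_J|z(r,\gamma(r))|\,\ed r.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $B\ge\kappa_1+2\kappa+4$ and put
\[
j=Bi,\qquad\rho=\rho_j,\qquad L=n\log\tfrac1\rho,\qquad\lambda=\ex^{-\kappa L}.
\]
Then $\rho\le\frac1n$ and $n\log n\le L\le2B^2ni^2$. For large $i$ it follows that $L\le n^2$ and $\lambda\ge2\ex^{-n^2}$.

Let $z\in\clS_J$ be fixed. By Assumption~\ref{A:uc}, the set where $|z|\ge\lambda$ is $(\rho_j,n^{-2\kappa})$-thick over $J^+$. Since $2^j|J^+|=\frac12n^{B-1}$, Assumption~\ref{A:path}(ii) gives
\begin{equation}\label{miss}
\PP\Bigl(\max_{r\in J^+}|z(r,\gamma(r))|<\lambda\Bigr)\le\exp\bigl(-n^{B-1-2\kappa}/(2K)\bigr).
\end{equation}
Let $G_J$ be the event that $[\gamma]_{1/3}\le n$ and that the maximum in~\eqref{miss} is at least $\lambda$ for every element of the finite set from Lemma~\ref{L:net}. That set is deterministic. Therefore the complement of $G_J$ has probability at most
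\[
K\ex^{-n^2/K}+\exp\bigl(n^{\kappa_1}-n^{\kappa_1+3}/(2K)\bigr)\le C\ex^{-n^2/K}.
\]

On $G_J$, by density, \emph{every} $z\in\clS_J$ satisfies $|z(r,\gamma(r))|\ge\lambda/2$ for some $r\in J^+$. The function $r\mapsto z(r,\gamma(r))$ is $\frac16$-H\"older continuous on $J^+$ with constant $Cn^{\kappa+1}$. Its modulus is thus at least $\lambda/4$ on an interval of length $(c\lambda n^{-\kappa-1})^6$. Since $\lambda\le n^{-n}$, for large $i$ we obtain
\[
\int_J|z(r,\gamma(r))|\,\ed r\ge\lambda^8\ge\exp(-16\kappa B^2ni^2).
\]
As $\norm{z(s+\frac1n)}{H}\le K$, this proves~\eqref{step} for all multiples of elements of $\clS_J$. For any other error trajectory, the first term on the right of~\eqref{step} already bounds the left side.
\end{proof}

\subsection{Proof of the main Theorem~\ref{T:main}}
Put $A_i\coloneqq C_12^ii^2$. Let $i_*$ be the least integer not smaller than $i_0$ such that $G_J$ occurs for all dyadic $J\subset I$ of length at most $2^{-i_*}$. There are at most $2^l$ dyadic intervals of length $2^{-l}$ in $I$. Hence, for $i\ge i_0$,
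\[
\PP(i_*>i)\le C\sum_{l\ge i}2^l\ex^{-4^l/K}\le C\ex^{-c4^i}.
\]
Thus $i_*$ is almost surely finite. Since $A_{i+1}=o(4^i)$, all moments of $\Gamma_0\coloneqq K\exp(A_{i_*})$ are bounded as stated.

Let $m_l\coloneqq8C_1l^2$, so that
\begin{equation}\label{gain}
m_l2^l\ge A_{l+1}\qquad\text{for all }l\ge1.
\end{equation}
Write $\tau=t-s\le1$, and let $i_1$ be the least positive integer such that
\[
2^{-i_1}+\sum_{l\ge i_1}m_l2^{-l}\le\tau.
\]
The left side is at most $Ci_1^22^{-i_1}$. By minimality, $2^{i_1}\le C\tau^{-1}\log^2(\ex/\tau)$, and so $A_{i_1}\le C\tau^{-1}\log^4(\ex/\tau)$.

Let $i=\max\{i_1,i_*\}$, and let $t'$ be the largest multiple of $2^{-i}$ not exceeding $t$. Going backward from $t'$, place $m_i$ consecutive intervals of length $2^{-i}$, then $m_{i+1}$ intervals of length $2^{-i-1}$, and so on. All of them are dyadic and lie in $[s,t]$, and~\eqref{step} holds on each.

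Starting at $t'$, substitute these inequalities successively into one another. The integral over an interval of length $2^{-i}$ receives a coefficient at most $\ex^{A_i}$. For $l>i$, the integral over an interval of length $2^{-l}$ receives a coefficient at most $\exp(A_l-m_{l-1}2^{l-1})$, which is at most $1$ by~\eqref{gain}. The remaining term tends to zero because $z$ is bounded in $H$. Therefore
\[
\norm{z(t)}{H}\le K\norm{z(t')}{H}\le K\ex^{A_i}\int_s^t|z(r,\gamma(r))|\,\ed r.
\]
Since $A_i\le A_{i_*}+A_{i_1}$, this gives~\eqref{obs}.\qed

\section{The sensor paths}\label{S:paths}

\subsection{Satisfiability of Assumption~\ref{A:path} for the path~\eqref{path}}
Let $\tilde\gamma$ be obtained from~\eqref{path} by deleting the terms of level $j$. Both $\gamma$ and $\tilde\gamma$ take values in $\Omega_0$, and they have a deterministic Lipschitz bound $\Lambda$ independent of $j$. This gives~(i).

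For~(ii), set $\rho_j=\frac\delta2\ex^{-j^2}$. For large $j$ this lies in the required range, $\rho_j^2\le2^{-j-2}$, and $\Lambda\rho_j\le1$. Freeze all the variables of levels other than $j$. The interval $J'$ consists of $2^j|J'|$ intervals $[k2^{-j},(k+1)2^{-j}]$. Let $s_k$ be the midpoint of one of them. Thickness at $(s_k,\tilde\gamma(s_k))$ provides a time $s_k'\in[s_k-\rho_j^2,s_k]$ at which $\clE$ fills a fraction at least $p$ of the ball
\[
B(\tilde\gamma(s_k),\rho_j)\subset B(\tilde\gamma(s_k'),2\rho_j).
\]
The point $\gamma(s_k')=\tilde\gamma(s_k')+2\rho_j\xi_{j,k}$ is uniformly distributed in the larger ball. Hence $(s_k',\gamma(s_k'))\in\clE$ with conditional probability at least $2^{-d}p$. These events are conditionally independent for different $k$. So the conditional probability of avoiding $\clE$ is at most $\exp(-2^{-d}p\,2^j|J'|)$, whatever the frozen values, and~(ii) follows by Fubini's theorem.

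\subsection{Satisfiability of Assumption~\ref{A:path} for Brownian paths}\label{sS:BM}
On a torus, let $\gamma(t)=x_0+\delta W_t$, where $W$ is a standard Brownian motion, and let $I\subset[0,\infty)$. Property~(i) follows from Fernique's theorem. For~(ii), let $\rho_j^2=2^{-j-1}$ and split $J'$ into intervals $[t-2\rho_j^2,t]$. Condition on the path up to time $t-2\rho_j^2$, and let $x$ be its position at that time. For each $t'\in[t-\rho_j^2,t]$, the conditional density of $\gamma(t')$ on $B(x,\rho_j)$ is at least $c\rho_j^{-d}$, where $c=c(\delta,d)$. By thickness, the path meets $\clE$ during this interval with conditional probability at least $cp$. The Markov property now gives~(ii).

\section{Second-order equations with measurable data}\label{S:RD}
Let $H=L^2(\Omega)$, and let $\clY$ be the set of $R$-bounded solutions of~\eqref{RD} on $I_0$. The difference of a pair $\pi=(y,\tilde y)$ solves
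\begin{equation}\label{lin}
\p_tz-\Delta z=az+b\cdot\nabla z,\qquad z|_{\p\Omega}=0,
\end{equation}
where the boundary condition is void on a torus. Here $(a,b)$ is the average of the derivative of $F$ along the segment from $(\tilde y,\nabla\tilde y)$ to $(y,\nabla y)$. These coefficients are bounded uniformly in $\pi$. We let $U_\pi$ be the solution operator of~\eqref{lin}.

\subsection{Satisfiability of Assumptions~\ref{A:smooth} and~\ref{A:dep}}\label{sS:RD12}
The energy estimate bounds $U_\pi$ in $\clL(H)$. Apply the parabolic $L^p$ estimates finitely many times, with cutoffs in time at scale $\tau$, raising the exponent from $2$ to some $p>d+2$. Each step costs a power of $\tau^{-1}$. The parabolic Sobolev embedding then gives
\begin{equation}\label{reg}
\norm{z}{C^{1/2}([s+\tau,t_0+T]\times\overline\Omega)}+\sup_{t\ge s+\tau}\norm{z(t)}{W^{1,\infty}}\le C\tau^{-C}\norm{z(s)}{H}.
\end{equation}
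This proves Assumption~\ref{A:smooth}.

Applying~\eqref{reg} with $s=t_1$ to differences of elements of $\clY$, we see that $\pi-\pi'$ is bounded in $W^{1,\infty}$ on $I$ by $C\norm{\pi(t_1)-\pi'(t_1)}{H\times H}$. If $\alpha$ is the H\"older exponent of the derivatives of $F$, the corresponding coefficients therefore differ in $L^\infty(I\times\Omega)$ by at most $C\norm{\pi(t_1)-\pi'(t_1)}{H\times H}^\alpha$. The energy estimate for the difference of the two linear equations yields Assumption~\ref{A:dep}.

\subsection{Satisfiability of Assumption~\ref{A:uc}}
When $\Omega$ has a boundary we use the following result of Phung, Wang, and Zhang~\cite{PWZ}, proved earlier for convex domains in~\cite{PW}. For each nonempty open set $\omega\subset\Omega$ there are $\theta\in(0,1)$ and $C$, depending only on $\Omega$, $\omega$, and the $L^\infty$ bounds of $a$ and $b$, such that the solutions of~\eqref{lin} satisfy
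\begin{equation}\label{PWZ}
\norm{z(t)}{L^2(\Omega)}\le\ex^{C/(t-s)}\norm{z(t)}{L^2(\omega)}^\theta\norm{z(s)}{L^2(\Omega)}^{1-\theta},\qquad0<t-s\le1.
\end{equation}

Let $n$ be large, $J=[s,s+\frac1n]$, $z\in\clS_J$, and $\rho\le\frac1n$. Fix $x_*\in\Omega_0$ and $[t_*-\rho^2,t_*]\subset J^+$, and translate so that $x_*=0$. By the energy estimate and~\eqref{reg},
\begin{equation}\label{twoside}
\norm{z(t)}{H}\ge c\ex^{-n}\quad\text{and}\quad\norm{z(t)}{W^{1,\infty}}\le\ex^{Cn}\qquad\text{for }t\in[s+\tfrac1{4n},s+\tfrac1n].
\end{equation}

\smallskip\noindent\emph{Step 1: localization.}
For $0<\sigma\le\frac1{4n}$ and $x\in\R^d$, set
\[
u(\sigma,x)\coloneqq\chi(x)z(t_*-\sigma,x),\qquad g\coloneqq-\p_\sigma u-\Delta u.
\]
On a torus, $z$ is extended periodically and $\chi=1$. Otherwise $\chi\in C_c^\infty(B(0,\delta))$ satisfies $0\le\chi\le1$ and equals $1$ on $B(0,\delta/2)$. Let $\|\cdot\|_\sigma$ be the $L^2$ norm for the probability density $(4\pi\sigma)^{-d/2}\ex^{-|x|^2/(4\sigma)}$. We claim that, for $\sigma_0=c/n$ with $c$ small,
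\begin{equation}\label{loc}
\|g\|_\sigma\le C(\|u\|_\sigma+\|\nabla u\|_\sigma)\ \text{ on }(0,\sigma_0],\qquad\ex^{-Cn}\le\|u\|_\sigma\le\ex^{Cn}\ \text{ on }[\tfrac{\sigma_0}2,\sigma_0].
\end{equation}
On a torus this follows directly from~\eqref{lin} and~\eqref{twoside}. In the other case, choose finitely many balls $\omega\subset\Omega$ such that each $B(x,\delta/4)$ with $x\in\Omega_0$ contains one of them. Then~\eqref{PWZ} and~\eqref{twoside} give $\norm{z(t_*-\sigma)}{L^2(B(0,\delta/4))}\ge\ex^{-Cn}$. The function $g-au-b\cdot\nabla u$ is supported in $\{\delta/2\le|x|\le\delta\}$ and is bounded by $\ex^{Cn}$. Consequently
\[
\|u\|_\sigma^2\ge\sigma^{-d/2}\ex^{-Cn-\delta^2/(64\sigma)},\qquad\|g-au-b\cdot\nabla u\|_\sigma^2\le\sigma^{-d/2}\ex^{Cn-\delta^2/(16\sigma)},
\]
which proves~\eqref{loc}. In both cases $\|u\|_\sigma>0$ on $(0,\sigma_0]$.

\smallskip\noindent\emph{Step 2: the order of vanishing.}
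Let $v(\sigma,\zeta)=u(\sigma,\sqrt\sigma\zeta)$ and $\tilde g(\sigma,\zeta)=\sigma g(\sigma,\sqrt\sigma\zeta)$. We work in the $L^2$ space with density $(4\pi)^{-d/2}\ex^{-|\zeta|^2/4}$, whose norm we denote by $\|\cdot\|$. There $A\coloneqq-\Delta+\frac12\zeta\cdot\nabla$ is self-adjoint, $(Av,v)=\|\nabla v\|^2$, and $\|v\|=\|u\|_\sigma$. We have
\[
\sigma\p_\sigma v=Av-\tilde g.
\]
Define the frequency $N(\sigma)\coloneqq(Av,v)/\|v\|^2$. It is locally absolutely continuous, since $z$ is a strong solution for $t>s$. By~\eqref{loc}, $\|\tilde g\|^2\le C\sigma(1+N)\|v\|^2$. Hence
\begin{gather}
\sigma N'=\frac{2\|Av-Nv\|^2-2(Av-Nv,\tilde g)}{\|v\|^2}\ge-\frac{\|\tilde g\|^2}{2\|v\|^2}\ge-C\sigma(1+N),\label{freq1}\\
\tfrac12N-C\le\sigma(\log\|v\|)'=N-\frac{(\tilde g,v)}{\|v\|^2}\le2N+C.\label{freq2}
\end{gather}
Integrating the lower bound in~\eqref{freq2} over $[\sigma_0/2,\sigma_0]$ and using~\eqref{loc}, we find a point of this interval where $N\le Cn$. By~\eqref{freq1}, $N\le Cn$ on all of $(0,\sigma_0/2]$. The upper bound in~\eqref{freq2} then gives $\|u\|_\sigma\ge\sigma^{Cn}$ for $\sigma\le\sigma_0/2$.

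Take $\sigma=\rho^4$, so that $\|u\|_\sigma^2\ge\ex^{-CL}$. The region $|x|\ge\rho/4$ contributes at most $\exp(Cn-c\rho^{-2})$ to $\|u\|_\sigma^2$. This is negligible for large $n$, because $n\le L\le\rho^{-1}\log\frac1\rho$. With
\[
M(r)\coloneqq\max\{|z(t,x)|\mid t_*-r^2\le t\le t_*,\ |x|\le r\},
\]
we conclude that $M(\rho/4)\ge\ex^{-CL}$.

\smallskip\noindent\emph{Step 3: a ball on which $z$ is large.}
By~\eqref{twoside}, $M(\rho/2)\le\ex^{CL}M(\rho/4)$. Divide $[\rho/4,\rho/2]$ into $\lceil CL\rceil$ intervals of equal length $h$. One of them, say $[r,r+h]$, satisfies $M(r+h)\le\ex M(r)$. Let $M(r)$ be attained at $(t',x')$. Then $|z|\le\ex M(r)$ on $[t'-h^2,t']\times B(x',h)$. The interior gradient estimate for~\eqref{lin} gives $|\nabla z(t',\cdot)|\le CM(r)/h$ on $B(x',h/2)$. Therefore
\[
|z(t',\cdot)|\ge\tfrac12M(r)\ge\ex^{-CL}\qquad\text{on }B(x',ch)\subset B(0,\rho).
\]
This ball fills a fraction at least $cL^{-d}$ of $B(0,\rho)$. Assumption~\ref{A:uc} follows for large $K$ and $\kappa$.

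\section{The Kuramoto--Sivashinsky and Navier--Stokes models}\label{S:KS}
Both models can be written as
\[
\p_ty+\nu(-\Delta)^my=-\nu_1\Delta y+\clB(y,y)+f.
\]
For~\eqref{KS} we take $m=2$, $H=L^2(\Omega)$, and $\clB(y,\tilde y)=-\frac{\nu_0}2\nabla y\cdot\nabla\tilde y$. For~\eqref{NS} we take $m=1$ and $\nu_1=0$, and $H$ is the space of divergence-free fields. With the orthogonal projection $\Pi$ onto $H$, we set $\clB(y,\tilde y)=-\Pi(y\cdot\nabla)\tilde y$ and replace $f$ by $\Pi f$. In both cases $U_\pi$ is the solution operator of
\begin{equation}\label{lin2}
\p_tz+\nu(-\Delta)^mz=\clR_\pi z\coloneqq-\nu_1\Delta z+\clB(y,z)+\clB(z,\tilde y).
\end{equation}

For~\eqref{KS}, adding a constant to a solution gives another solution and leaves $\clR_\pi$ unchanged. We therefore include in $\clY$ only the solutions with zero mean at the initial time. Their means stay bounded on the time window, and the difference of any two $R$-bounded solutions is still an error trajectory.

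\subsection{Satisfiability of Assumptions~\ref{A:smooth} and~\ref{A:dep}}
We use the Gevrey norms of Foias and Temam~\cite{FT89},
\[
\norm{v}{r,\sigma}^2\coloneqq\sum_k(1+|k|^2)^r\ex^{2\sigma|k|}|\widehat v_k|^2.
\]
The algebra property gives $\norm{\clB(y,y)}{d+1,\sigma}\le C\norm{y}{d+2,\sigma}^2$. Start at any time $t'$ and put $Y(t)=\norm{y(t)}{d+2,t-t'}^2$. The energy estimate, justified by Galerkin approximation, gives $Y'\le C(1+Y^2)$ as long as $t-t'$ is less than half the radius of analyticity of $f$. Since $Y(t')\le C$, the function $Y$ stays bounded for a time independent of $t'$. Hence there is $\sigma_1>0$ such that all the solutions considered satisfy
\[
\norm{y(t)}{d+2,2\sigma_1}\le C
\]
on the second half of the given time window. We take this half as the interval $I_0$ of Section~\ref{sS:abstract}, and let $\clY$ consist of the restrictions to it.

Young's inequality for convolutions now gives
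\begin{equation}\label{Rbound}
\norm{\clR_\pi z}{r,\sigma}\le C_r\norm{z}{r+m,\sigma},\qquad r\ge0,\quad0\le\sigma\le\sigma_1.
\end{equation}
Successive energy estimates for~\eqref{lin2} yield $\norm{z(t)}{qm,0}\le C_q(t-s)^{-q/2}\norm{z(s)}{H}$ for every integer $q\ge0$. The equation gives similar bounds for $\p_tz$. Thus~\eqref{reg} and Assumption~\ref{A:smooth} hold. Moreover,
\[
\norm{(\clR_\pi-\clR_{\pi'})z}{H}\le C\norm{\pi(t)-\pi'(t)}{W^{1,\infty}}\norm{z}{W^{1,2}},
\]
so Assumption~\ref{A:dep} follows as in Section~\ref{sS:RD12}.

\subsection{Satisfiability of Assumption~\ref{A:uc}}
Let $z\in\clS_J$ with $J=[s,s+\frac1n]$, and put $\sigma(t)=\sigma_1\min\{2n(t-s),1\}$. By~\eqref{Rbound},
\[
\tfrac{\ed}{\ed t}\norm{z}{0,\sigma(t)}^2\le4n\sigma_1\norm{z}{1/2,\sigma(t)}^2-c\norm{z}{m,\sigma(t)}^2+C\norm{z}{0,\sigma(t)}^2\le Cn^2\norm{z}{0,\sigma(t)}^2.
\]
Fix $t\in J^+$. Since $|J|=\frac1n$, we obtain $\norm{z(t)}{0,\sigma_1}\le\ex^{Cn}$. Hence $z(t,\cdot)$ is holomorphic and bounded by $\ex^{Cn}$ in the strip $|\operatorname{Im}x|<\sigma_1/2$. On the other hand, $\norm{z(t)}{H}\ge c\ex^{-n}$. So some component $\phi$ of $z(t,\cdot)$ satisfies $|\phi(x')|\ge c\ex^{-n}$ at a real point $x'$.

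Let $x_*\in\Omega$ and $\rho\le\frac1n$. By periodicity we may suppose that $|x'-x_*|\le C$. We claim that
\begin{equation}\label{anlow}
\sup_{B(x_*,\rho)}|\phi|\ge\ex^{-C_2L}.
\end{equation}
This is clear if $|x'-x_*|\le\rho$. Otherwise, restrict $\phi$ to the complex line through $x_*$ and $x'$. In the resulting planar strip, slit along the real segment of length $2\rho$ centered at $x_*$, the harmonic measure of the slit at $x'$ is at least $c/\log\frac1\rho$. The two-constants theorem then gives~\eqref{anlow}.

Let $Q$ be the Taylor polynomial of $\phi$ at $x_*$ of degree $D=\lceil(C_2+1)n\rceil$. For large $n$, the Cauchy estimates give
\[
|\phi-Q|\le\ex^{Cn}(C\rho)^D\le\tfrac18\ex^{-C_2L}\qquad\text{on }B(x_*,\rho).
\]
Markov's inequality on this ball reads $\sup|\nabla Q|\le CD^2\rho^{-1}\sup|Q|$. Hence $|Q|\ge\frac12\sup|Q|$ on a fraction at least $cn^{-2d}$ of the ball. On that subset $|\phi|\ge\frac14\ex^{-C_2L}$. This proves Assumption~\ref{A:uc}, with $t'=t$ in the definition of thickness.

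\section{The observer and further consequences}\label{S:conseq}

\subsection{Proof of the Main Result}
Fix $(R,T,t_0)$. By shortening the window from the left, we may suppose that $T\le2$. Sections~\ref{S:paths}--\ref{S:KS} verify the assumptions with constants independent of $t_0$. Theorem~\ref{T:main}, applied to $z=y-\tilde y$ on the whole interval $I$, gives~\eqref{goal} and the moment bounds. The best constant in~\eqref{goal} is measurable, since it is a lower semicontinuous function of the path.

Almost surely, \eqref{goal} holds simultaneously for all integers $R$ and all windows with rational endpoints. Any other window contains a rational one, and the energy estimate carries the bound forward to its right endpoint.\qed

\subsection{An exact observer}
Suppose that $y_\ttr$ is $R$-bounded on $[0,\infty)$ and that the output~\eqref{output} is perturbed to
\[
w(t)=y_\ttr(t,\gamma(t))+\eta(t),\qquad\eta\in L^1_{\rm loc}([0,\infty)).
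\]
As $y_\ttr$ is Lipschitz in space, $\eta$ may also account for errors in the position of the sensor. Fix $T>0$. For each integer $k\ge1$, consider the misfit
\[
\int_{(k-1)T}^{kT}|y(t,\gamma(t))-w(t)|\,\ed t
\]
on the set of solutions which are $R$-bounded on $[(k-1)T,(k+1)T]$. Let $y^k$ attain its infimum up to a tolerance $\varepsilon_k\ge0$, and define the estimate by $y_\tte\coloneqq y^k$ on $[kT,(k+1)T)$. It uses only past measurements and needs no initial guess.

\begin{corollary}
There are random constants $\Gamma_k$, with $\sup_k\E\,\Gamma_k^q<\infty$ for all $q\ge1$, such that
\[
\norm{y_\tte(t)-y_\ttr(t)}{L^2(\Omega)}\le\Gamma_k\bigl(2\norm{\eta}{L^1((k-1)T,kT)}+\varepsilon_k\bigr),\qquad kT\le t<(k+1)T.
\]
If $\eta=0$, we can take $\varepsilon_k=0$, and then $y_\tte(t)=y_\ttr(t)$ for all $t\ge T$. For $T=1$ there are realizations of~\eqref{path} with $\sup_k\Gamma_k<\infty$.
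\end{corollary}

\begin{proof}
The reference state is a competitor, and its misfit is $\norm{\eta}{L^1((k-1)T,kT)}$. Hence the outputs of $y^k$ and $y_\ttr$ differ in $L^1((k-1)T,kT)$ by at most $2\norm{\eta}{L^1((k-1)T,kT)}+\varepsilon_k$. Apply~\eqref{goal} and then the energy estimate on $[kT,(k+1)T]$. This gives the inequality, with $\Gamma_k$ a fixed multiple of the best constant in~\eqref{goal}.

For $T=1$, the constant $\Gamma_k$ depends only on those $\xi_{j,l}$ whose bumps are supported in $(k-1,k)$. These groups of variables are disjoint. We choose the values in each group so that $\Gamma_k\le\E\,\Gamma_k$.
\end{proof}

\subsection{A sensor carried by the flow}

\begin{corollary}
Let $y_\ttr$ be an $R$-bounded solution of~\eqref{NS} on $[0,T]$, and let the sensor follow
\[
\ed\gamma=y_\ttr(t,\gamma)\,\ed t+\delta\,\ed W_t,\qquad\gamma(0)=x_0.
\]
Then~\eqref{goal} holds almost surely, with $t_0=0$ and some $\Gamma<\infty$. In particular, the velocity recorded along this one trajectory determines $y_\ttr(T)$ among $R$-bounded solutions.
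\end{corollary}

\begin{proof}
By Section~\ref{sS:BM} and Theorem~\ref{T:main}, the assertion holds for $x_0+\delta W$. The drift is bounded, so by Girsanov's theorem the law of $\gamma$ is absolutely continuous with respect to the law of that path.
\end{proof}

\subsection{Null controllability with one scalar control}
Let $\Omega$ be as for~\eqref{RD}, and let $a,b$ be bounded and measurable in $(t,x)$. Consider
\begin{equation}\label{control}
\p_ty-\Delta y=ay-\operatorname{div}(by)+u(t)\boldsymbol\delta_{\gamma(t)},\qquad y|_{\p\Omega}=0,\qquad y(0)=y_0\in L^2(\Omega),
\end{equation}
where $\boldsymbol\delta_x$ is the Dirac mass at $x$. The final state is defined by transposition:
\begin{equation}\label{transp}
\langle y(T),\varphi(T)\rangle=(y_0,\varphi(0))_{L^2}+\int_0^Tu(t)\varphi(t,\gamma(t))\,\ed t
\end{equation}
for all solutions of $-\p_t\varphi-\Delta\varphi=a\varphi+b\cdot\nabla\varphi$, $\varphi|_{\p\Omega}=0$, with $\varphi(T)\in C_c^\infty(\Omega)$.

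\begin{corollary}
For almost every path~\eqref{path} there is $\Gamma_0<\infty$ with the following property. For all $T\in(0,1]$ and $y_0\in L^2(\Omega)$ there is a control $u$ such that the solution of~\eqref{control} satisfies $y(T)=0$ and
\[
\norm{u}{L^\infty(0,T)}\le\Gamma_0\exp\bigl(CT^{-1}\log^4(\ex/T)\bigr)\norm{y_0}{L^2(\Omega)}.
\]
\end{corollary}

\begin{proof}
The function $z(t)=\varphi(-t)$ solves an equation of the form~\eqref{lin}, and $t\mapsto\gamma(-t)$ is again of the form~\eqref{path}. Take $I_0=[-2,0]$ and $\clY=\{0\}$, and let $U_\pi$ be the solution operator of that equation. Assumption~\ref{A:dep} is trivial. The verification of Assumptions~\ref{A:smooth} and~\ref{A:uc} in Section~\ref{S:RD} used only the bounds on $a$ and $b$. By~\eqref{obs} on $[-T,0]$, the map $\varphi(\cdot,\gamma(\cdot))\mapsto-(y_0,\varphi(0))_{L^2}$ is a well-defined linear functional on a subspace of $L^1(0,T)$, with norm at most the stated bound. The Hahn--Banach theorem represents it by some $u\in L^\infty(0,T)$ with the same norm. Then~\eqref{transp} gives $y(T)=0$.
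\end{proof}

\section{Final remarks}
For the equations considered here, an arbitrarily small smooth motion reduces the number of point sensors to one and replaces asymptotic recovery by exact recovery in finite time. The size of the solutions and the strength of the instability affect only the constant $\Gamma$.

We make no claim that this constant is of practical size. Also, our observer solves a minimization problem on each window, whereas the one in~\cite{RS} is explicit. Whether an explicit output injection can work with one slow sensor remains open.

For~\eqref{KS} and~\eqref{NS} we needed a spatially analytic force. The obstacle to removing this restriction is Assumption~\ref{A:uc}, which we have not proved for fourth-order or Stokes operators with rough lower-order terms.

Finally, almost every $C^\infty$ path gives~\eqref{goal} for all $T>0$, while for the heat equation with $d\ge2$ no analytic path does. It would be interesting to locate the threshold within the Gevrey classes.

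\appendix
\section{Two obstructions}
Here $\Omega=(\R/2\pi\Z)^d$.

\begin{proposition}
Let $d\ge2$, and let the paths $\gamma^1,\dots,\gamma^S$ be real analytic near $t=0$. For every sufficiently small $T>0$, there is no constant $\Gamma$ such that all solutions of $\p_tz=\Delta z$ satisfy
\[
\norm{z(T)}{L^2(\Omega)}\le\Gamma\max_{1\le i\le S}\ \sup_{0<t<T}|z(t,\gamma^i(t))|.
\]
\end{proposition}

\begin{proof}
The paths extend holomorphically to a closed disc $|t|\le r$. The real trigonometric polynomials with frequencies $|k|\le\lambda$ form a space of dimension at least $c\lambda^2$. For large $\lambda$ we can therefore choose $z(0)$ in this space, with unit norm, such that each function $z(t,\gamma^i(t))$ vanishes at $t=0$ to order at least $c\lambda^2/(2S)$. These functions are bounded by $\ex^{C\lambda^2}$ on the disc. By the Schwarz lemma they are bounded by $\ex^{C\lambda^2}(T/r)^{c\lambda^2/(2S)}$ on $[0,T]$, for $T<r$. On the other hand, $\norm{z(T)}{L^2(\Omega)}\ge\ex^{-\lambda^2T}$. For small $T$, the inequality fails as $\lambda\to\infty$.
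\end{proof}

\begin{proposition}
For every smooth path $\gamma$ there are a smooth potential $a$ and a solution of $\p_tz-\Delta z=az$ such that $z(t,\gamma(t))=0$ and $z(t,\cdot)\ne0$ for all $t$.
\end{proposition}

\begin{proof}
Let $\gamma_1$ be the first coordinate of the path. Put
\[
\vartheta=x_1-\gamma_1(t),\qquad\phi=-\tfrac14\dot\gamma_1(t)\sin2\vartheta,\qquad z=\ex^\phi\sin\vartheta.
\]
Then $z$ vanishes along the path. A direct computation gives $\p_tz-\Delta z=az$ with
\[
a=1+\p_t\phi-\Delta\phi-|\nabla\phi|^2-\dot\gamma_1\sin2\vartheta.\qedhere
\]
\end{proof}

\end{document}
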